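\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\pp{{\mathfrak p}}
\let\phi=\varphi

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Local monomialization and factorization of excellent local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Local Monomialization, Local Factorization, Excellent Ring, Valuation}

\begin{abstract}
Local monomialization along an arbitrary valuation is established for extensions of excellent local domains which contain $\QQ$ and are essentially of finite type. This answers a question of Cutkosky in equicharacteristic zero, in all dimensions. Abhyankar's local factorization conjecture follows for excellent regular local rings containing $\QQ$.
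\end{abstract}

\maketitle

\section{Introduction}

We show that local monomialization and local factorization are true for excellent local rings of equicharacteristic zero.

A monoidal transform of a Noetherian local domain $T$ is a local ring $T[P/z]_{\mathfrak n}$ which dominates $T$, where the center $P$ is a prime ideal such that $T/P$ is regular and $0\ne z\in P$. It is along a valuation $\nu$ if $\nu$ dominates it. A finite sequence of monoidal transforms will be called a {\it transform}. We write $m_T$, $k_T$ and $\hat T$ for the maximal ideal, residue field and completion of $T$.

In what follows $R\subset S$ are local domains with quotient fields $K\subset L$, $S$ dominates $R$, and $\nu$ is a valuation of $L$ whose valuation ring $V$ dominates $S$.

\begin{Definition} The extension $R\rightarrow S$ is monomial if $R$ and $S$ are regular, and have regular parameters $x_1,\ldots,x_m$ and $y_1,\ldots,y_n$ such that
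$$
x_i=\delta_i\prod_{j=1}^n y_j^{a_{ij}}\mbox{ for }1\le i\le m,
$$
where the $\delta_i$ are units of $S$ and $(a_{ij})$ has rank $m$. A local monomialization of $R\rightarrow S$ along $\nu$ is a commutative diagram
$$
\begin{array}{ccccc}
R_1&\rightarrow&S_1&\subset&V\\
\uparrow&&\uparrow\\
R&\rightarrow&S
\end{array}
$$
in which the vertical arrows are transforms along $\nu$ and $R_1\rightarrow S_1$ is monomial.
\end{Definition}

The main theorem is as follows.

\begin{Theorem}\label{A} Suppose that $R$ is excellent and contains $\QQ$, and that $S$ is essentially of finite type over $R$. Then $R\rightarrow S$ has a local monomialization along $\nu$.
\end{Theorem}

Nothing is assumed about the dimensions, the residue fields or the rank of $\nu$. A more precise form is given in Theorem \ref{Strong}.

In Question 1.3 of \cite{C3}, Cutkosky asks whether a local monomialization always exists when $L/K$ is finite and separable and $R$ and $S$ are excellent of the same dimension. He shows there that the answer is no in positive characteristic. The next theorem shows that it is yes in equicharacteristic zero.

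\begin{Theorem}\label{B} Suppose that $R$ and $S$ are excellent and contain $\QQ$, and that $L/K$ is finite. Then $R\rightarrow S$ has a local monomialization along $\nu$ if and only if
\begin{equation}\label{dim}
\dim S+{\rm trdeg}_{k_R}k_S=\dim R.
\end{equation}
In particular, it has one if $\dim S=\dim R$.
\end{Theorem}

Combining this with Karu's theorem on cones \cite{K}, we obtain the factorization of birational extensions which was conjectured by Abhyankar.

\begin{Theorem}\label{C} Suppose that $R$ and $S$ are excellent regular local rings containing $\QQ$, that $K=L$, and that either $\dim S=\dim R$ or $S$ is essentially of finite type over $R$. Then there exists a regular local ring $T$ which is a transform along $\nu$ of both $R$ and $S$.
\end{Theorem}

In rank one we can also drop all finiteness conditions on $L/K$. Let $\hat L$ be the completion of $L$ for $\nu$. A derivation $D$ from a ring $T$ to $\hat L$ is {\it bounded} if $\nu(D(T))$ is bounded from below.

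\begin{Theorem}\label{D} Suppose that $R$ and $S$ are excellent regular local rings containing $\QQ$, that $k_S$ is finitely generated over $k_R$, and that $\nu$ has rank one. Then $R\rightarrow S$ has a local monomialization along $\nu$ if and only if every bounded derivation $R\rightarrow\hat L$ extends to a bounded derivation $S\rightarrow \hat L$.
\end{Theorem}

When $R$ is essentially of finite type over a field of characteristic zero, Theorem \ref{A} is due to Cutkosky (\cite{C1} and \cite{C2}). He proved the analogous theorem for analytic maps in \cite{C5}, and Belotto da Silva and Bierstone treated quasianalytic maps in \cite{BB}. For general excellent rings, local monomialization has been known in dimension two, where it holds for all defectless extensions \cite{C4}. The relative desingularization of Abramovich, Temkin and W\l odarczyk \cite{ATW} is global, but it uses stack theoretic blow ups and modifications of the base which need not be products of monoidal transforms.

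A birational extension of two dimensional regular local rings is a product of quadratic transforms \cite{Ab}. The examples of Sally \cite{Sa} and Shannon \cite{Sh} show that in higher dimension $S$ must be blown up as well. Christensen \cite{Ch} proved Theorem \ref{C} for certain valuations of three dimensional function fields. For algebraic local rings of characteristic zero it follows from \cite{C1} and \cite{K}. Abramovich and Temkin \cite{AT} proved weak factorization for quasi excellent $\QQ$-schemes, in which blow ups and blow downs may alternate many times.

An excellent regular local ring need not have a coefficient field, enough derivations, or subrings of functions of a part of its parameters. All of these exist in the completion. However, nonzero elements of the completion can have infinite value, and a formal change of variables need not come from the ring. We construct a formal algorithm in which every series is needed only up to a finite value, and then approximate the two resulting sequences of blow ups. The pattern of the formal induction, in which one more variable of $R$ is made into a variable of $S$ at each stage, is that of \cite{C1}, \cite{C2} and \cite{C5}. Further debts to these papers are recorded where they occur.

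\section{An outline of the argument}

Sections \ref{SecTrans} - \ref{SecOne} concern a valuation of rank one. After resolution of singularities and completion we have a homomorphism
$$
A=k[[x_1,\ldots,x_r,u_1,\ldots,u_m]]\rightarrow B=\kappa[[y_1,\ldots,y_s,v_1,\ldots,v_n]],
$$
where the $y_j$ have rationally independent values and each $x_i$ is a constant times a monomial in $y$. Assuming that $u_i=v_i$ for $i\le l$, we must achieve $u_{l+1}=v_{l+1}$.

In Lemma \ref{Expand} we monomialize a partial derivative of $u_{l+1}$ and integrate. This gives
$$
u_{l+1}=P+Mw,
$$
where $P$ is a series in $y,v_1,\ldots,v_l$, $M$ is a monomial in $y$ and $w$ can be taken as a variable. In Lemma \ref{Elim} we remove $P$ by transformations of $A$. The invariant which drops there is the degree over $k(x)$ of the algebraic closure of $k(x)$ in $\kappa(y)$. To begin, we need a partial derivative of finite value. It is provided by the extension of bounded derivations (Lemma \ref{Finite}). In Section \ref{SecOne} we replace the formal blow ups by blow ups of $R$ and $S$.

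The general case is proven in Section \ref{SecRank} by induction on the rank. For this induction we must also keep given elements and all exceptional divisors monomial.

\section{Preliminaries on excellent rings and valuations}

From now on all rings contain $\QQ$. If $T\rightarrow T'$ is a transform with centers $P_j$, then the ideals $P_jT'$ are principal. We call their generators the {\it exceptional elements} of the transform.

\begin{Theorem}[Hironaka]\label{Hir} Suppose that $T$ is an excellent local domain.
\begin{enumerate}
\item[1)] ${\rm Spec}(T)$ can be made regular by a sequence of blow ups with regular centers lying over its singular locus.
\item[2)] If $T$ is regular and $I\ne 0$ is an ideal, then there is a sequence of blow ups with regular centers lying over the zero set of $I$, after which $I$ is invertible and is supported on a simple normal crossings divisor.
\end{enumerate}
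\end{Theorem}

These are given by Main Theorems I and II of \cite{H}; for 1) see also Theorem 1.2.1 of \cite{T}. We use 2) along a valuation, with $I$ a product of ideals $(f)$ and $(a,b)$. It then gives a transform which contains finitely many given elements of the valuation ring. This transform has regular parameters in which finitely many given nonzero elements of $T$, and all exceptional elements, are monomials up to units.

By Abhyankar's inequality \cite{Ab}, a valuation of the quotient field which dominates a Noetherian local domain $T$ has finite rank and rational rank, and its residue field has finite transcendence degree over $k_T$. We also use the dimension inequality, and the dimension formula for extensions essentially of finite type of an excellent domain (Theorems 15.5 and 15.6 of \cite{M}).

The next lemma is a form of the criterion of Heinzer, Huneke and Sally \cite{HHS}.

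\begin{Lemma}\label{Spot} Suppose that $R$ is excellent, $S$ is regular, $L/K$ is finite and (\ref{dim}) holds. Then $S$ is essentially of finite type over $R$.
\end{Lemma}

\begin{proof} Let $y_1,\ldots,y_d$ be regular parameters of $S$. Choose a normal local ring $T$ of $L$, essentially of finite type over $R$ and dominated by $S$, such that $y_j\in T$ and $k_S/k_T$ is algebraic. Then $\dim T=d$ by the dimension formula. We may assume that $d>0$.

The order valuation ring $W$ of $S$ has residue field $k_S(y_2/y_1,\ldots,y_d/y_1)$. Its center on the normalization of $T[y_2/y_1,\ldots,y_d/y_1]$ therefore has height one, so $W$ is the local ring of this center. Hence $k_W$ and its subfield $k_S$ are finitely generated over $k_R$, and we may enlarge $T$ so that $k_T=k_S$. Now $\hat T\rightarrow\hat S$ is surjective. It is an isomorphism since $\hat T$ is a domain of dimension $d$. Thus $S\subset \hat T\cap L=T$.
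\end{proof}

\section{Toric transforms}

Suppose that $T$ is a regular local ring with a local homomorphism $\theta$ to a valuation ring. We write $\nu(g)$ for the value of $\theta(g)$. Let $z_1,\ldots,z_h$ be part of a regular system of parameters, with $\theta(z_i)\ne0$, and let $\Lambda$ be the group of Laurent monomials in these variables.

If $\nu(z_i)\le\nu(z_j)$, the monoidal transform along $\theta$ with center $(z_i,z_j)$ replaces $z_j$ with $z_j/z_i$. If this quotient is a unit, we remove it from the list of variables. A sequence $T\rightarrow T'$ of such steps is a {\it toric transform} in $z$. The final variables $z'$ and the removed units $\xi$ together form a basis of $\Lambda$. By induction on the number of steps, $T'$ is a localization of $T[z',\xi^{\pm1}]$, the $z'$ are part of a regular system of parameters, and
\begin{equation}\label{stratum}
T'/(z')\mbox{ is a localization of the Laurent polynomial ring }(T/(z))[\xi^{\pm1}].
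\end{equation}
The elements of $\Lambda\cap T'$, and so the exceptional elements, are monomials in $z'$ up to units. The transform is {\it reduced} if the values of the $z'$ are rationally independent.

The following form of Zariski's Perron algorithm \cite{Z} is well known (compare Lemma 4.1 of \cite{C5}).

\begin{Lemma}\label{Perron} Every toric transform can be continued to a reduced one which contains a given finite set of elements of $\Lambda$ of nonnegative value.
\end{Lemma}

\begin{proof} Let $\alpha$ be the exponent vector of an element of $\Lambda$ in the current variables. If $\alpha$ has entries of both signs, blow up the two variables with a largest and a smallest entry. One of these entries is replaced with their sum. Thus the triple consisting of the number of variables, $\max\alpha-\min\alpha$, and the number of extreme entries decreases lexicographically. Eventually there are no entries of opposite signs. If the value is nonnegative, the element is then in the ring.

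If the values of the variables are dependent, apply this to a nontrivial monomial in them of value zero. Its exponent vector becomes zero, so some variable is removed. This can happen only finitely often.
\end{proof}

\begin{Definition}\label{DefM} An extension $R\rightarrow S$ of regular local rings is strongly monomial if there are regular parameters $x_1,\ldots,x_r,u_1,\ldots,u_m$ of $R$ and $y_1,\ldots,y_s,v_1,\ldots,v_n$ of $S$ such that $\nu(y_1),\ldots,\nu(y_s)$ are rationally independent and
$$
x_i=\delta_iy^{a_i}\mbox{ for }1\le i\le r,\qquad u_i=v_i\mbox{ for }1\le i\le m,
$$
where the $\delta_i$ are units and the $a_i\in\NN^s$ are linearly independent.

An extension $R\rightarrow S$ of regular local rings has property (M) along $\nu$ if for all finite sets $\mathcal F\subset R$ and $\mathcal G\subset S$ of nonzero elements there are transforms $R\rightarrow R_1$ and $S\rightarrow S_1$ along $\nu$ such that
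\begin{enumerate}
\item[1)] $S_1$ dominates $R_1$ and $R_1\rightarrow S_1$ is strongly monomial,
\item[2)] the elements of $\mathcal F$ and the exceptional elements of $R\rightarrow R_1$ are monomials in $x$ up to units of $R_1$, and
\item[3)] the elements of $\mathcal G$ and the exceptional elements of $S\rightarrow S_1$ are monomials in $y$ up to units of $S_1$.
\end{enumerate}
\end{Definition}

In the next lemma we do not assume that $R\subset S$.

\begin{Lemma}\label{ToStrong} Suppose that $R$ and $S$ are regular local subrings of $L$ dominated by $\nu$, with regular parameters $x_1,\ldots,x_m$ and $y_1,\ldots,y_n$. Let $S'$ be a toric transform of $S$ in $y$ and put $S^+=S+m_SS'$. Suppose that $R\subset S^+$ and $x_i=\delta_iy^{a_i}$, where the $\delta_i\in S^+$ are units of $S'$ and the $a_i$ are linearly independent. Then for every reduced toric transform $R_1$ of $R$ in $x$, we can continue $S'$ to a reduced toric transform $S_1$ such that $R_1\rightarrow S_1$ is strongly monomial. The $x$ and $y$ of Definition \ref{DefM} are the variables $x'$ and $y'$ of these toric transforms.
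\end{Lemma}

\begin{proof} A Laurent monomial in $x$ is a unit of $S'$ times a Laurent monomial in $y$. By Lemma \ref{Perron} we can thus choose a reduced $S_1$ which dominates $R_1$. The $x_i'$ are monomials in $y'$ up to units. Their exponent vectors are independent because their values are.

We have $m_SS_1\subset(y')$, so $S^+$ maps into the subfield $k_S$ of $S_1/(y')$. By (\ref{stratum}), the map $R_1/(x')\rightarrow S_1/(y')$ is a localization of a map
$$
k_R[\xi^{\pm1}]\rightarrow k_S[\xi^{\pm 1}]\rightarrow k_S[\eta^{\pm1}],
$$
in which the $\xi_i$ go to constants times multiplicatively independent monomials in $\eta$. The first arrow is an extension of the ground field. The second is, up to translation, a surjection of tori. In characteristic zero both are flat with regular fibers. Hence regular parameters of $R_1/(x')$ are part of a regular system of parameters of $S_1/(y')$, and we lift them to obtain the $u_i$ and $v_j$.
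\end{proof}

\section{Formal transformations}\label{SecTrans}

In Sections \ref{SecTrans} - \ref{SecOne}, $\nu$ has rank one and takes real values. Let $\hat V$ be the valuation ring of $\hat L$, and let $\hat K$ be the closure of $K$ in $\hat L$. A local homomorphism from a Noetherian local ring $T$ to $\hat V$ extends uniquely to $\hat T$ by continuity. The completion of a monoidal transform will be called a formal monoidal transform.

\begin{Definition} Suppose that $\Omega$ is $\hat K$ or $\hat L$. A frame in $\Omega$ is a power series ring $B=\kappa[[y_1,\ldots,y_s,v_1,\ldots,v_n]]$, with its coefficient field and variables, together with a local homomorphism $\theta:B\rightarrow\hat V\cap\Omega$. We require that $s\ge1$, that $\nu\theta(y_1),\ldots,\nu\theta(y_s)$ be a basis of $\nu(\Omega^*)\otimes\QQ$, and that the residue field of $\Omega$ be algebraic over $\kappa$.
\end{Definition}

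The map $\theta$ may have a kernel. We write $\nu(g)=\nu\theta(g)\in\RR\cup\{\infty\}$ and $B_t=\kappa[[y,v_1,\ldots,v_t]]$. Let $I_\gamma$ be the ideal generated by the monomials in $y$ of value greater than $\gamma$.

A {\it term} is an element $cy^\alpha$ with $c\in\kappa^*$ and $\alpha\in\ZZ^s$. Terms of equal value differ by a constant factor. Every unit of $B[1/y_1\cdots y_s]$ is uniquely the product of a term and an element of $1+m_B$, and the group $1+m_B$ is uniquely divisible.

We use three types of transformations of a frame.
\begin{enumerate}
\item[1)] The completion of a toric transform in $y$.
\item[2)] The replacement of $v_t$ with $v_t-\Phi$, where $\Phi$ is in the maximal ideal of $B_{t-1}$.
\item[3)] When $\nu(v_t)<\infty$, the completion of a reduced toric transform in $y,v_t$, with the variables given by Lemma \ref{Type3}.
\end{enumerate}
Types 2) and 3) are said to be {\it in} $v_t$. A sequence of transformations in $v_1,\ldots,v_t$ may also include type 1).

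By Lemma \ref{Perron}, type 1) makes finitely many given terms divide each other in the order of their values. In particular, it turns an element of $I_\gamma\cap B_t$ into a term of value greater than $\gamma$ times an element of $B_t$.

The normalization of units in the next lemma is the one used in Section 5 of \cite{C5}.

\begin{Lemma}\label{Type3} The ring $B'$ of 3) is a frame $\kappa'[[y',v']]$ such that $\kappa'/\kappa$ is finite, terms of $B$ are terms of $B'$, $v_j'=v_j$ for $j\ne t$, and
$$
v_t=M(1+v_t')
$$
for a term $M$ of $B'$. Further, $\kappa'(y')=\kappa(y)(M)$, and a power of each $y_j'$ is a constant times a Laurent monomial in $y$.
\end{Lemma}

\begin{proof} The reduced transform has $s$ variables $z_1,\ldots,z_s$ and one removed unit $\xi$, whose residue is algebraic over $\kappa$. The algebraic closure $\kappa'$ of $\kappa$ in $B'$ is a coefficient field. Write $\xi=cU$ with $c\in\kappa'$ and $U\in1+m_{B'}$. By (\ref{stratum}), $\kappa'=\kappa(c)$, and $z$, $U-1$ and the $v_j$ with $j\ne t$ are regular parameters.

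The exponent $b$ of $v_t$ in $\xi$ is nonzero, since the $\nu(y_j)$ are independent. If $N\in\Lambda$ has exponent $a$ in $v_t$, put $\tilde N=NU^{-a/b}$. The map $N\mapsto\tilde N$ is multiplicative, with $\tilde y_j=y_j$ and $\tilde\xi=c$. Set $y_j'=\tilde z_j$, $M=\tilde v_t$ and $v_t'=U^{1/b}-1$. Then $y,M$ and $y',c$ generate the same multiplicative group, and the exponent matrix of $y$ in $y'$ is nonsingular. All of the assertions follow.
\end{proof}

Thus every transformation maps terms to terms, $B_t$ into $B_t'$ and $I_\gamma$ into $I_\gamma'$. We usually keep the same names for the new frame and its variables.

\begin{Definition} A pair consists of a frame $A=k[[x_1,\ldots,x_r,u_1,\ldots,u_m]]$ in $\hat K$, a frame $B=\kappa[[y,v]]$ in $\hat L$, and a local homomorphism $\phi:A\rightarrow B$ which commutes with $\theta$ and takes terms to terms, such that $\kappa$ is finitely generated over $k$. The pair has level $l$ if $\phi(u_i)=v_i$ for $1\le i\le l$.
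\end{Definition}

We regard $F=k(x)$ as a subfield of $G=\kappa(y)$, and omit $\phi$ on $A_l$. Let $e$ be the degree over $F$ of the algebraic closure of $F$ in $G$. It is finite since $G/F$ is finitely generated.

\begin{Lemma}\label{Lift} Suppose that $\phi:A\rightarrow B$ is a pair. Let $A\rightarrow A'$ be of type 1), or of type 3) in a variable $u_t$ such that $\phi(u_t)=M(1+h)$ with $M$ a term and $h\in m_B$. Then after a transformation of $B$ of type 1), $\phi$ extends to a pair $A'\rightarrow B$. For type 3), we have $\phi(u_t')=h$, and $F'=F(M)$ is finite over $F$.
\end{Lemma}

\begin{proof} The ring $A'$ is obtained by adjoining finitely many Laurent monomials of nonnegative value, localizing and completing. Their images are terms times units, so they lie in $B$ after type 1). The extended map commutes with $\theta$, so it is local and passes to $A'$. It takes $k'$ into $\kappa$, which is algebraically closed in $B$.

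A power of $\phi(x_i')$ is a term by Lemma \ref{Type3}. Since $1+m_B$ is torsion free, $\phi(x_i')$ is a term. For the last statement, compare the factorization of $u_t$ in Lemma \ref{Type3} with $M(1+h)$.
\end{proof}

For a pair of level $l$, the following are the {\it joint} transformations.
\begin{enumerate}
\item[a)] Type 1) on $B$, or type 1) on $A$ followed by Lemma \ref{Lift}.
\item[b)] Type 2) in $u_t$ with $t\le l$, and the same change of $v_t$.
\item[c)] Type 3) in $v_t$ with $t\le l$, and then type 3) in $u_t$ by Lemma \ref{Lift}.
\end{enumerate}
A transformation is {\it permissible} if it is joint, or if it is a transformation of $B$ alone in some $v_t$ with $t>l$. Permissible transformations preserve the level $l$. Every sequence of transformations of $A$ in $u_1,\ldots,u_l$ can be performed jointly. We call the pair {\it stable} if no sequence of joint transformations lowers $e$.

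\begin{Lemma}\label{Stable} Joint transformations do not increase $e$, so they can make any pair stable. If a stable pair with fields $F\subset G$ is jointly transformed into one with fields $F'\subset G'$, then the new pair is stable, and $G$ and $F'$ are linearly disjoint over $F$.
\end{Lemma}

\begin{proof} By Lemmas \ref{Type3} and \ref{Lift}, $F'/F$ is finite and $G'=GF'$. Let $E$ be the algebraic closure of $F$ in $G$. The extension $G/E$ is regular. Hence $G$ and $EF'$ are linearly disjoint over $E$, and $EF'$ is algebraically closed in $G'$. Thus $e'=[EF':F']\le e$. Equality means that $E$ and $F'$, and therefore $G$ and $F'$, are linearly disjoint over $F$.
\end{proof}

\section{Preparation and decomposition of series}

Suppose that $\gamma\ge0$. An element of a frame is {\it $\gamma$-prepared} if it is in $I_\gamma$ or is a term times a unit. This property is preserved by transformations. The sum of a $\gamma$-prepared element and an element of $I_\gamma$ is $\gamma$-prepared after type 1).

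The proof of the first lemma is Zariski's reduction of multiplicity \cite{Z}, in the version with a Tschirnhaus transformation of Section 8 of \cite{C5}. We must allow for infinite values.

\begin{Lemma}\label{Prep} Suppose that $B$ is a frame and $g\in B_t$. Then $g$ can be $\gamma$-prepared by a sequence of transformations in $v_1,\ldots,v_t$.
\end{Lemma}

\begin{proof} If $t=0$, use type 1) to make the ideal generated by the monomials of $g$ principal.

Suppose that $t>0$ and that the lemma holds for $t-1$ and all $\gamma$. Put $z=v_t$ and expand $g=\sum g_iz^i$ with $g_i\in B_{t-1}$. We $\gamma$-prepare finitely many $g_i$ which generate the ideal of all of them. If they all lie in $I_\gamma$, then so does $g$. Otherwise, after type 1), $g$ is a term times a series $f$ with
$$
d={\rm ord}\,f(0,\ldots,0,z)<\infty.
$$
We show by induction on $d$ that $f$ can be $\gamma$-prepared. If $d=0$ it is a unit. If $d>0$, then $\partial^{d-1}f/\partial z^{d-1}$ is a unit times $z-\Phi$ with $\Phi\in B_{t-1}$. After type 2) we have
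$$
f=\tau z^d+\sum_{i\le d-2}f_iz^i,
$$
where $\tau$ is a unit and $f_i\in B_{t-1}$.

Suppose that $\nu(z)=\infty$. We $\gamma$-prepare $f|_{z=0}$ and choose a monomial $M$ in $y$ with $\nu(M)>\gamma$. Replace $z$ with $z+M$ and perform type 3), so that $z+M=M'(1+z')$. Since $\theta(z)=0$, the term $M'/M$ has value $0$ and residue $1$. Thus $M'=M$ and $z=Mz'$. Now $f-f|_{z=0}\in I_\gamma$, and we are done.

Suppose that $\nu(z)<\infty$. We $d\nu(z)$-prepare all of the $f_i$ and perform type 3), with $z=M(1+z')$. Then
$$
f=\tau M^d(1+z')^d+\sum_{i\le d-2}f_iM^i(1+z')^i.
$$
After type 1), the coefficients $\tau M^d$ and $f_iM^i$ generate the same ideal as a term $N$. Their quotients by $N$ are constant modulo $(y,v_1,\ldots,v_{t-1})$; for $\tau$ this is because $z\in(y)$. Hence $f/N$ reduces to $p(1+z')$, where $p(Z)$ is a nonzero polynomial of degree at most $d$ in which $Z^{d-1}$ does not occur. In characteristic zero $p$ is not a multiple of $(Z-1)^d$. So $f/N$ has a smaller $d$.
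\end{proof}

The next lemma refines the decomposition of a series by classes of exponents which was introduced in \cite{C2} and is used in Section 7 of \cite{C5}. We also decompose the coefficients over $k$.

\begin{Lemma}\label{Dec} Suppose that a pair of level $l$ is stable and $P\in B_l$. Then after joint transformations,
$$
P\equiv Q+P'\bmod I_\gamma,
$$
where $Q\in A_l$, and either $P'=0$ or $P'=MU$ with $U\in1+m_{B_l}$ and $M$ a term which is not in $F$. If $P\in m_B$ then $Q\in m_A$.
\end{Lemma}

\begin{proof} Modulo $I_\gamma$, $P$ is a finite sum of monomials in $y$ of value at most $\gamma$, with coefficients in $\kappa[[u_1,\ldots,u_l]]$. Call two terms equivalent if their quotient is a constant times a Laurent monomial in $x$. After a joint transformation a), those of our monomials which are equivalent to $1$ are constants times monomials in $x$. Choosing the representatives of the other classes with sufficiently negative exponents in $x$, we get
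$$
P\equiv\sum_{j=0}^pN_jP_j\bmod I_\gamma,\qquad P_j\in C:=\kappa[[x,u_1,\ldots,u_l]],
$$
where $N_0=1,N_1,\ldots,N_p$ are inequivalent terms of value at most $\gamma$.

Fix a basis of $\kappa$ over $k$ which contains $1$. Its coordinate functions, applied to coefficients, give $A_l$-linear maps $\pi_\lambda:C\rightarrow A_l$. Let $\pi_0$ belong to $1$. Put $Q=\pi_0(P_0)$ and replace $P_0$ with $P_0-Q$. The last assertion of the lemma is then clear.

Let $J_j$ be the ideal of $A_l$ generated by all $\pi_\lambda(P_j)$, and let $f_{j1},f_{j2},\ldots$ be minimal generators. The ideal $J_jC$ is closed, so
$$
P_j=\sum_ib_{ji}f_{ji}\mbox{ with }b_{ji}\in C.
$$
Since $\pi_0(P_0)=0$, we may subtract $\pi_0(b_{0i})$ from $b_{0i}$. Let $c_{ji}$ be the constant term of $b_{ji}$. The elements $\pi_\lambda(P_j)=\sum_i\pi_\lambda(b_{ji})f_{ji}$ span $J_j/m_{A_l}J_j$. Hence for fixed $j$ the $c_{ji}$ are linearly independent over $k$. Also $\pi_0(c_{0i})=0$. Comparing exponents of $y$, we conclude that
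\begin{equation}\label{indep}
\mbox{$1$ and the terms $c_{ji}N_j$ are linearly independent over $F$.}
\end{equation}

By Lemma \ref{Prep} applied to $A$, we can $(\gamma-\nu(N_j))$-prepare all $f_{ji}$ by joint transformations. Statement (\ref{indep}) stays true for the new field $F$, by Lemma \ref{Stable}. After type 1), each $N_jb_{ji}f_{ji}$ is either in $I_\gamma$, or is $c_{ji}N_jM_{ji}$ times an element of $1+m_{B_l}$, with $M_{ji}$ a term of $A$. Let $P'$ be the sum of those of the second kind. If there are any, let $M$ be the sum of the $c_{ji}N_jM_{ji}$ of least value. By (\ref{indep}), $M\notin F$. In particular $M\ne0$, so $M$ is a term, and $P'=MU$ after type 1).
\end{proof}

\begin{Lemma}\label{PrepRel} Suppose that a pair has level $l$ and $g\in B_t$ with $t\ge l$. Then $g$ can be $\gamma$-prepared by permissible transformations in $v_1,\ldots,v_t$.
\end{Lemma}

\begin{proof} Suppose that $t=l$. Make the pair stable, apply Lemma \ref{Dec} to $g$, and $\gamma$-prepare $Q$ in $A$ by joint transformations. By stability $M$ is still not in $F$, so it cannot cancel a term of $A$. Hence $g$ is $\gamma$-prepared after type 1).

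For $t>l$, repeat the inductive step of Lemma \ref{Prep}. Apart from preparing elements of $B_{t-1}$, it uses only type 1) and transformations in $v_t$, which are permissible.
\end{proof}

\begin{Lemma}\label{Expand} Suppose that a pair has level $l$ and $g\in B_t$ with $t\ge l$. Then after permissible transformations in $v_1,\ldots,v_t$,
$$
g=P+Mw,
$$
where $P\in B_l$, $M\in B$ is a term, $w\in B_t$, and one of the following holds.
\begin{enumerate}
\item[1)] $\partial w/\partial v_j$ is a unit for some $j$ with $l<j\le t$.
\item[2)] $\nu(M)>\gamma$.
\end{enumerate}
If $t>l$ and $\nu(\partial g/\partial v_t)<\infty$, then we can achieve 1).
\end{Lemma}

\begin{proof} We use induction on $t$, taking $w=0$ if $t=l$. Suppose that $t>l$. If $g'=\partial g/\partial v_t$ has finite value, first increase $\gamma$ so that $\gamma\ge\nu(g')$.

We $\gamma$-prepare $g'$ by Lemma \ref{PrepRel}. By the chain rule, the derivative of $g$ with respect to the new $v_t$ is $g'$ times a term of nonnegative value. Performing type 1) and integrating, we obtain
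$$
g=g_0+M_1v_th,\qquad g_0\in B_{t-1},\ h\in B_t,
$$
where $M_1$ is a term, and $h$ is a unit or $\nu(M_1)>\gamma$. If $\nu(g')<\infty$, then $g'\notin I_\gamma$, so $h$ is a unit.

Apply the induction hypothesis to $g_0$ and $\max\{\gamma,\nu(M_1)\}$ to get $g_0=P+M_0w_0$, and make one of $M_0,M_1$ divide the other. If $\nu(M_1)\le\nu(M_0)$, take $M=M_1$ and $w=v_th+(M_0/M_1)w_0$. Then 1) holds if $h$ is a unit, and 2) holds otherwise. If $\nu(M_0)<\nu(M_1)$, then $w_0$ satisfies 1). So does $w=w_0+(M_1/M_0)v_th$, and we take $M=M_0$.
\end{proof}

\section{Formal monomialization}

\begin{Lemma}\label{Elim} Suppose that a pair has level $l<m$. Put $z=u_{l+1}$ and suppose that $\phi(z)=P+Mw$, with $P\in B_l$, $M\in B$ a term and $w\in B$. Then there is a sequence of joint transformations and transformations of $A$ in $u_{l+1}$, ending in a pair of level $l$, such that the new variable $z'=u_{l+1}$ satisfies
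$$
z=Q+Nz'\quad\mbox{and}\quad\phi(z')=\frac MN(w+P^*).
$$
Here $Q\in A_l$, $P^*\in B_l$, and $N\in A$ is a term which divides $M$ in $B$.
\end{Lemma}

\begin{proof} If $\nu(M)=0$, take $Q=0$ and $N=1$. So assume that $\nu(M)>0$, which gives $P\in m_B$. We use induction on $e$.

Make the pair stable and apply Lemma \ref{Dec} to $P$ with $\gamma=\nu(M)$. Replace $z$ with $z_1=z-Q$, so that
$$
\phi(z_1)=P'+P''+Mw\mbox{ with }P''\in I_\gamma\cap B_l.
$$
If $\nu(P')\ge\nu(M)$, then $M$ divides $P'+P''$ after type 1), and we are done with $N=1$.

Otherwise $P'=M'U$ with $M'\notin F$ and $\nu(M')<\nu(M)$. After type 1),
$$
\phi(z_1)=M'\left(1+P_1+\frac M{M'}w\right)\mbox{ with }P_1\in m_{B_l}.
$$
By Lemma \ref{Lift} we can perform type 3) in $z_1$. This gives $z_1=M'(1+z_2)$ with $\phi(z_2)=P_1+(M/M')w$. The field $G$ is unchanged, while $F$ is replaced with its proper finite extension $F(M')$. Hence $e$ has dropped. Apply the induction hypothesis to $z_2$ and substitute into $z=Q+M'(1+z_2)$.
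\end{proof}

Suppose that $T$ is a Noetherian local ring with a local homomorphism $\theta:T\rightarrow\hat V$. We regard $\hat L$ as a $T$-module through $\theta$. By the Leibniz rule a bounded derivation $T\rightarrow\hat L$ is continuous, so it extends uniquely to a bounded derivation of $\hat T$. By the quotient rule it also extends uniquely to a monoidal transform $T[P/z]_{\mathfrak n}$ along $\theta$ with $\theta(z)\ne0$. The extension is bounded, because finitely many elements are adjoined and only elements of value zero are inverted. Consequently, the following condition on a map of such rings is not affected by these transforms or by completion, on either side.
\begin{equation}\tag{D}
\mbox{Every bounded derivation of the source extends to one of the target.}
\end{equation}

\begin{Lemma}\label{Finite} Suppose that a pair of level $l<m$ satisfies (D), and let $g=\phi(u_{l+1})$. Then there exists $j>l$ such that $\nu(\partial g/\partial v_j)<\infty$.
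\end{Lemma}

\begin{proof} Assume that there is no such $j$. By the chain rule this stays true after transformations of $B$, since they map $B_l$ into the new $B_l$.

Let $D$ be a bounded derivation of $B$ which extends $\theta\circ\partial/\partial u_{l+1}$. Then $Dg=1$. Choose $\gamma\ge0$ so that
\begin{equation}\label{bounds}
D(A_l)=0,\qquad\nu(Dc)\ge-\gamma\mbox{ for }c\in\kappa,\qquad\nu(Dy_j)\ge\nu(y_j)-\gamma.
\end{equation}
These conditions persist, with the same $\gamma$, under all of our transformations of the pair. Indeed, the new field $F$ is algebraic over the old one, so $D$ vanishes on it. Hence $D$ vanishes on the new $u_1,\ldots,u_l$, and by continuity on the new $A_l$. The bound for a new constant follows by differentiating its minimal polynomial over $\kappa$, as nonzero constants have value zero. The bound for a new $y_j$ follows since a power of it is a constant times a Laurent monomial in the old $y$.

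Apply Lemma \ref{Expand} to $g$ with $t=n$. Case 1) is excluded by our assumption. So by Lemma \ref{Elim} we reach a pair in which
$$
g=Q+Mh,\qquad Q\in A_l,\ h\in B,\ \nu(M)>\gamma.
$$
The $\partial h/\partial v_j$ with $j>l$ have infinite value. Therefore $Dh=D_0h$, where
$$
D_0=D-\sum_{j>l}(Dv_j)\,\theta\circ\partial/\partial v_j.
$$
The bounded derivation $D_0$ kills every $v_j$ and agrees with $D$ on $\kappa[y]$. By (\ref{bounds}) and continuity, $\nu(D_0h)\ge-\gamma$. Thus $Dg=h\,DM+M\,Dh$ has value at least $\nu(M)-\gamma>0$. This contradicts $Dg=1$.
\end{proof}

\begin{Proposition}\label{Formal} Suppose that a pair satisfies (D). Then it can be brought to level $m$ by transformations of $A$ and $B$ and changes of the variables $v$.
\end{Proposition}

\begin{proof} Suppose that the pair has level $l<m$, and write $z$ for the current $u_{l+1}$. By Lemma \ref{Finite} we may reorder $v_{l+1},\ldots,v_n$ so that $\partial\phi(z)/\partial v_n$ has finite value. Apply case 1) of Lemma \ref{Expand} and then Lemma \ref{Elim}. Since $\partial w/\partial v_j$ is still a unit for some $j>l$, we can take $w+P^*$ minus its constant term $c$ as the variable $v_{l+1}$. We then have
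$$
\phi(z)=M(c+v_{l+1})
$$
for a term $M\in B$.

Suppose that $c=0$. If $\nu(v_{l+1})=\infty$, choose $b$ with $\nu(x_1^b)>\nu(M)$ and make $M$ divide $x_1^b$. Then replace $z$ with $z+x_1^b$ and $v_{l+1}$ with $v_{l+1}+x_1^b/M$. So we may assume that $\nu(v_{l+1})<\infty$. Type 3) in $v_{l+1}$ now gives the same form with $c=1$. If $c\ne0$, we reach $c=1$ by rescaling $M$ and $v_{l+1}$.

Finally, type 3) in $z$ gives a pair of level $l+1$, by Lemma \ref{Lift}.
\end{proof}

\section{Valuations of rank one}\label{SecOne}

\begin{Lemma}\label{Approx} Suppose that $C$ is a local domain and $0\ne\mu\in m_C$. Let $T$ be a regular local ring dominated by $C$, let
$$
\hat T=T_{(0)}\rightarrow\cdots\rightarrow T_{(t)}
$$
be formal monoidal transforms with centers $P_j\subset T_{(j)}$, and let $\psi:T_{(t)}\rightarrow C$ be a homomorphism which maps the maximal ideal into $\mu C$. Suppose that $c,N\ge1$ are integers such that $\mu^c\in\psi(P_j)C$ for all $j$, and $\psi(a)\equiv a\bmod\mu^{N+tc}$ for all $a\in T$.

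Then there exist a transform $T\rightarrow T'$ dominated by $C$, with centers $P_0',\ldots,P'_{t-1}$, and an isomorphism $\sigma:T_{(t)}\rightarrow\hat T'$ such that
\begin{enumerate}
\item[1)] $\psi\sigma^{-1}(a)\equiv a\bmod\mu^N$ for $a\in T'$,
\item[2)] $\sigma(a)\equiv a\bmod m_{\hat T'}^N$ for $a\in T$, and
\item[3)] $P_j'T'$ and $\sigma(P_jT_{(t)})$ have generators which are congruent modulo $m_{\hat T'}^N$.
\end{enumerate}
\end{Lemma}

\begin{proof} We use induction on $t$, the case $t=0$ being trivial. Write $\hat T=k[[z_1,\ldots,z_d]]$, where $P_0=(z_1,\ldots,z_h)$ and $z_1$ generates $P_0T_{(1)}$. Choose $z_i^*\in T$ with $z_i^*\equiv z_i\bmod m_{\hat T}^{N+tc}$. Let $\rho$ be the $k$-automorphism of $\hat T$ with $\rho(z_i)=z_i^*$. It is congruent to the identity modulo $m_{\hat T}^{N+tc}$, so
$$
\psi\rho^{-1}(a)\equiv a\bmod\mu^{N+tc}\mbox{ for }a\in T.
$$
In particular $z_i^*\equiv\psi(z_i)$. The element $\psi(z_1)$ divides $\mu^c$ and divides $\psi(z_i)$ for $i\le h$. Hence $z_i^*/z_1^*$ lies in $C$ and is congruent to $\psi(z_i/z_1)$ modulo $\mu^{N+(t-1)c}$.

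Let $P_0'=(z_1^*,\ldots,z_h^*)$ and $T^*=T[P_0'/z_1^*]$. The map $\rho^{-1}$ induces an isomorphism $T^*\otimes_T\hat T\cong\hat T[P_0/z_1]$. On $T^*$, the map $\psi\rho^{-1}$ and the inclusion into $C$ are congruent modulo $\mu^{N+(t-1)c}$. They therefore pull $m_C$ back to the same prime $\mathfrak n$, and they are still congruent on $T_1=T^*_{\mathfrak n}$. So $T_1$ is a monoidal transform dominated by $C$, and $\rho$ induces an isomorphism $T_{(1)}\cong\hat T_1$.

Use this isomorphism to apply the induction hypothesis to $T_1$. We get 1), and 3) for $j\ge1$. Statement 2) follows from 2) for $T_1$ and the congruence $\rho(a)\equiv a$. Statement 3) for $j=0$ is 2) for $T_1$ applied to $z_1^*$.
\end{proof}

\begin{Proposition}\label{RankOne} Suppose that $R$ and $S$ are excellent and regular, $k_S/k_R$ is finitely generated, $\nu$ has rank one, and $R\rightarrow S$ satisfies (D). Then $R\rightarrow S$ has property (M).
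\end{Proposition}

\begin{proof} We first construct a pair. Choose elements of $R$ whose values span $\nu(K^*)\otimes\QQ$, and elements of $V\cap K$ whose residues are a transcendence basis of its residue field over $k_R$. Apply Theorem \ref{Hir}, and then Lemma \ref{Perron} to a full regular system of parameters. We may then assume that the residue field of $V\cap K$ is algebraic over $k_R$, and that $R$ has regular parameters $x,u$ such that $\nu(x_1),\ldots,\nu(x_r)$ is a basis of $\nu(K^*)\otimes\QQ$. We may also assume that the elements of $\mathcal F$ and the exceptional elements, which we add to $\mathcal F$, are monomials in $x$ up to units.

Do the same for $S$ and $\mathcal G$, obtaining parameters $y,v$. We can arrange at the same time that $S$ dominates the new $R$, and that the $x_i$ are monomials in $y$ up to units. If $r=0$, then $R=K$ and we are done. Otherwise choose a coefficient field $k$ of $\hat R$ and extend it to a coefficient field $\kappa$ of $\hat S$. The exponent matrix of $x$ has rank $r$, so after multiplying the $y_j$ by elements of $1+m_{\hat S}$, the $x_i$ are terms. Thus $\hat R\rightarrow\hat S$ is a pair of level $0$ which satisfies (D).

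Proposition \ref{Formal} gives sequences of formal monoidal transforms $\hat R\rightarrow A$ and $\hat S\rightarrow B$, and a compatible pair $\phi:A\rightarrow B$ of level $m$. Each center generates the ideal of a term of $A$, respectively of $B$. If $\nu(u_i)=\infty$, add $x_1$ to both $u_i$ and $v_i$. If $j>m$ and $\nu(v_j)=\infty$, add $y_1$ to $v_j$. We now have regular parameters $X=(x,u)$ and $Y=(y,v)$, all of finite value, with
$$
\phi(X_i)=c_iY^{a_i},\qquad c_i\in\kappa^*,
$$
where the $a_i$ are linearly independent.

Call a monomial in $Y$ {\it relevant} if, up to a unit, it is some $Y_j$, some $\phi(X_i)$, an element of $\mathcal G$, or a generator of the extension to $B$ of a center of either sequence. Call a monomial in $X$ relevant if, up to a unit, it is an element of $\mathcal F$ or generates the extension to $A$ of a center of $\hat R\rightarrow A$. Choose an integer $c\ge1$ such that the relevant monomials have value at most $c\min_j\nu(Y_j)$, respectively $c\min_i\nu(X_i)$. Let $t$ be the length of $\hat R\rightarrow A$, and put
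$$
N=c+1,\qquad N_1=N+tc.
$$
Number the $Y_j$ so that $Y_1$ has least value.

Apply Lemma \ref{Approx} to $\hat S\rightarrow B$, with $C=\hat V$, $\psi=\theta$, $\mu=\theta(Y_1)$ and exponent $N_1$. We obtain a transform $S_1$ of $S$ along $\nu$ and $\sigma:B\cong\hat S_1$. Choose regular parameters $y_j^*\in S_1$ with $y_j^*\equiv\sigma(Y_j)\bmod m_{\hat S_1}^{N_1}$. By 1) of the lemma, $\nu(y_j^*)=\nu(Y_j)$. From now on let $\mu=y_1^*$. By Lemma \ref{Perron} there is a toric transform $S_2$ of $S_1$ in $y^*$ such that $m_{S_1}S_2=\mu S_2$, and $(y^*)^\alpha$ divides $\mu^c$ whenever $Y^\alpha$ is relevant. For such an $\alpha$, a unit $\delta\in B$ and $a\in\hat S_2$, we have
\begin{equation}\label{close}
a\equiv\sigma(\delta Y^\alpha)\bmod\mu^N\ \Longrightarrow\ a=\delta'(y^*)^\alpha\mbox{ with }\delta'\equiv\sigma(\delta)\bmod\mu.
\end{equation}
If $a\in S_2$, then $\delta'$ is a unit of $S_2$ which lies in $S_1+\mu S_2$, by faithful flatness. So by 2) and 3) of the lemma, the elements of $\mathcal G$ and the exceptional elements of $S\rightarrow S_1$ are monomials in $y^*$ up to units of $S_2$.

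Now apply Lemma \ref{Approx} to $\hat R\rightarrow A$, with $C=\hat S_2$, $\psi=\sigma\phi$, the element $\mu$ and exponent $N$. Its hypotheses hold by (\ref{close}) and by 2) for $\sigma$. We obtain a transform $R_1\subset\hat S_2\cap L=S_2$ and $\tau:A\cong\hat R_1$. Since $\psi$ factors through $\hat S_1$, statement 1) shows that $R_1\subset S_1+\mu S_2$. Choose regular parameters $x_i^*\in R_1$ with $x_i^*\equiv\tau(X_i)\bmod m_{\hat R_1}^N$. By 1) and (\ref{close}),
$$
x_i^*=\delta_i(y^*)^{a_i}\mbox{ with units }\delta_i\in S_1+\mu S_2.
$$
In particular $\nu(x_i^*)=\nu(X_i)$. The argument for (\ref{close}) therefore gives a reduced toric transform $R_2$ of $R_1$ in $x^*$, in which the elements of $\mathcal F$ and the exceptional elements of $R\rightarrow R_1$ are monomials in $x^*$ up to units. Lemma \ref{ToStrong}, applied to $R_1$, $S_1$, $S_2$ and $R_2$, completes the proof.
\end{proof}

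\begin{proof}[Proof of Theorem \ref{D}] Condition (D) is sufficient by Proposition \ref{RankOne}. For necessity, it is enough to verify (D) for the completion $k[[x]]\rightarrow\kappa[[y]]$ of a monomial extension. As above we may assume that $k\subset\kappa$ and $x_i=c_iy^{a_i}$ with $c_i\in\kappa^*$. Let $D$ be a bounded derivation of $k[[x]]$. Extend $D|_k$ to $\kappa$ so that it vanishes on a transcendence basis. The extension is bounded since nonzero constants have value zero. The $a_i$ are independent, so we can solve
$$
\frac{Dx_i}{x_i}=\frac{Dc_i}{c_i}+\sum_ja_{ij}\frac{Dy_j}{y_j}
$$
for the $Dy_j$ in $\hat L$. This defines the required bounded derivation of $\kappa[[y]]$.
\end{proof}

\section{Monomialization along an arbitrary valuation}\label{SecRank}

Suppose that $\nu$ has rank at least two. Write it as the composite of a valuation $\nu_1$ of $L$ and a valuation $\overline\nu$ of the residue field of $\nu_1$, both of smaller rank. Reductions of the kind which follows are used in \cite{C1}, and for local uniformization in \cite{NS}.

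Let $T$ be an excellent regular local ring dominated by $\nu$, and let $\pp=\pp_T$ be the center of $\nu_1$ on $T$. Put $T^\circ=T_\pp$ and $\overline T=T/\pp$. A transform along $\nu$ is {\it neutral} if none of its centers is contained in the center of $\nu_1$. A neutral transform does not change $T^\circ$, and its exceptional elements are units of $T^\circ$.

\begin{Lemma}\label{Loc} With this notation, the following hold.
\begin{enumerate}
\item[1)] A neutral transform makes $\overline T$ regular.
\item[2)] Every transform of $T^\circ$ along $\nu_1$ is obtained from a transform of $T$ along $\nu$, by localizing and omitting neutral steps.
\item[3)] Every finite subset of $T^\circ\cap V$ is contained in a neutral transform of $T$.
\end{enumerate}
\end{Lemma}

\begin{proof} Suppose that $P\subset\pp$ is a prime such that $T^\circ/PT^\circ$ is regular. Resolve ${\rm Spec}(T/P)$ by 1) of Theorem \ref{Hir}, blow up the same centers over ${\rm Spec}(T)$, and localize at the center of $\nu$. This transform is neutral, since no center meets the fiber over $\pp$. The strict transform of ${\rm Spec}(T/P)$ is regular. It contains the center of $\nu_1$, and hence that of $\nu$. Taking $P=\pp$ gives 1). Blowing up the strict transform lifts the monoidal transform with center $PT^\circ$, which gives 2). For 3), write the elements as $a/b$ with $b\notin\pp$, and apply 2) of Theorem \ref{Hir} to the ideals $(a,b)$.
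\end{proof}

Suppose that $\overline T$ is regular, so that $\pp=(z_1,\ldots,z_n)$ is generated by part of a regular system of parameters. We use two kinds of neutral transforms.
\begin{enumerate}
\item[I)] Given a monoidal transform of $\overline T$ along $\overline\nu$, lift regular parameters generating its center to $w_1,\ldots,w_h\in T$, where $w_1$ has least value, and blow up $(w_1,\ldots,w_h)$. The result is a localization of $T[Z_2,\ldots,Z_h]/(w_1Z_i-w_i)$. Hence $\pp$ is still generated by $z$, and $\overline T$ is replaced with the given transform.
\item[II)] If $w\in T$ lifts a regular parameter of $\overline T$, blow up $(z_j,w)$. This replaces the generator $z_j$ of $\pp$ with $z_j/w$ and does not change $\overline T$.
\end{enumerate}
Let $w$ now denote a lift of a regular system of parameters of $\overline T$, and let $a,b\in T$. We have the following principle.
\begin{equation}\label{star}
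\begin{array}{l}
\mbox{If $\overline a$ is a unit times $\overline w^\beta$ and divides $\overline b$, then after transforms II),}\\
\mbox{$a$ is a unit times $w^\beta$ and divides $b$.}
\end{array}
\end{equation}
To see this, write $a=\delta w^\beta+p$ and $b=ac+p'$ with $\delta$ a unit and $p,p'\in\pp$, and divide every $z_j$ by $w^\beta$.

\begin{Lemma}\label{Adapt} Suppose that $z_1^\circ,\ldots,z_n^\circ$ are regular parameters of $T^\circ$. Then after a neutral transform, $\overline T$ is regular and $\pp=(z_1,\ldots,z_n)$, where each $z_j/z_j^\circ$ is a unit of $T^\circ$.
\end{Lemma}

\begin{proof} By Lemma \ref{Loc} we may assume that $\overline T$ is regular and $\pp=(z_1,\ldots,z_n)$. Suppose that the $z_j$ with $j<i$ are as required. Up to a unit of $T^\circ$, $z_i^\circ$ is $\sum h_jz_j$ with $h_j\in T$, and some $\overline h_j$ with $j\ge i$ is nonzero.

By Theorem \ref{Hir} for $\overline T$, transforms I), and a reordering of $z_i,\ldots,z_n$, we may assume that $\overline h_i$ is a unit times $\overline w^\beta$ and divides $\overline h_j$ for $j>i$. By (\ref{star}) the same then holds in $T$. This step divides all $z_j$ by the same monomial, so it only changes $\sum h_jz_j$ by a unit of $T^\circ$. Now substitute $w^\beta z_j$ for $z_j$ when $j<i$, using II). Our element becomes $h_i(z_i+\sum_{j\ne i}h_j'z_j)$ with $h_j'\in T$, and we take the second factor as the new $z_i$.
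\end{proof}

\begin{Theorem}\label{Strong} Suppose that $R$ and $S$ are regular local rings containing $\QQ$, $R$ is excellent and $S$ is essentially of finite type over $R$. Then $R\rightarrow S$ has property (M) along $\nu$.
\end{Theorem}

\begin{proof} We use induction on the rank of $\nu$. In rank zero $R$ and $S$ are fields.

Suppose that the rank is one. A bounded derivation $R\rightarrow\hat L$ extends to $K$, and then to $L$ since the characteristic is zero. The extension is bounded on every finitely generated $R$-subalgebra of $S$, and hence on $S$. So (D) holds and Proposition \ref{RankOne} applies.

Suppose that the rank is at least two. Apply the induction hypothesis to $R^\circ\rightarrow S^\circ$, $\nu_1$, $\mathcal F$ and $\mathcal G$, and lift both transforms by 2) of Lemma \ref{Loc}. Next apply Lemma \ref{Adapt} to $R$, make $S$ dominate $R$ again by 3) of Lemma \ref{Loc}, and apply Lemma \ref{Adapt} to $S$. Add all exceptional elements to $\mathcal F$ and $\mathcal G$. We now have regular rings $\overline R\subset\overline S$, with $\pp_R=(x_1,\ldots,x_m)$ and $\pp_S=(y_1,\ldots,y_n)$, and expressions
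\begin{equation}\label{eps}
x_i=\epsilon_iy^{a_i},\qquad f=\epsilon_fx^{\alpha_f}\mbox{ for }f\in\mathcal F,\qquad g=\epsilon_gy^{\beta_g}\mbox{ for }g\in\mathcal G.
\end{equation}
The $a_i$ are linearly independent. The $\epsilon_f$ are quotients of elements of $R\setminus\pp_R$, and the $\epsilon_i$ and $\epsilon_g$ are quotients of elements of $S\setminus\pp_S$. Let $\mathcal F'\subset R$ and $\mathcal G'\subset S$ consist of these numerators and denominators.

Apply the induction hypothesis to $\overline R\rightarrow\overline S$, the restriction of $\overline\nu$, and the images of $\mathcal F'$ and $\mathcal G'$. Lift the two transforms by I) to $R\rightarrow R_1$ and $S\rightarrow S_1$. Let $t$ in $R_1$ and $w$ in $S_1$ lift the full systems of regular parameters in which $\overline R_1\rightarrow\overline S_1$ is monomial. By (\ref{star}), after transforms II) of $R_1$, the elements of $\mathcal F'$ and the exceptional elements of $R\rightarrow R_1$ are monomials in $t$ up to units.

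We next make $S_1$ dominate $R_1$. Each step of $R\rightarrow R_1$ adjoins fractions $b/a$, where $a$ is an exceptional element. In $\overline S_1$, the element $\overline a$ is a unit times a monomial in $\overline w$, and it divides $\overline b$. Applying (\ref{star}) to one step at a time, we find transforms II) of $S_1$ after which $S_1$ contains, and so dominates, $R_1$. After further transforms II), the $t_i$, the elements of $\mathcal G'$ and the exceptional elements of $S\rightarrow S_1$ are monomials in $w$ up to units.

Let $x'$ and $y'$ be the resulting generators of $\pp_{R_1}$ and $\pp_{S_1}$. They are obtained from $x$ and $y$ by dividing by monomials in $t$ and $w$. Then $(x',t)$ and $(y',w)$ are regular systems of parameters. By (\ref{eps}), $x_i'$ is a unit times $(y')^{a_i}w^{b_i}$, and $b_i\ge0$ because $x_i'\in S_1$. In the same way the elements of $\mathcal F$ and $\mathcal G$ are monomials up to units. The exponent matrix of $(x',t)$ in $(y',w)$ is block triangular, and both diagonal blocks have independent rows. Thus $R_1\rightarrow S_1$ is monomial. Lemma \ref{ToStrong}, with $S'=S_1$, now gives (M).
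\end{proof}

\begin{proof}[Proof of Theorem \ref{A}] By Theorem \ref{Hir} there are regular transforms of $R$ and $S$ along $\nu$ such that the second dominates the first. Apply Theorem \ref{Strong} to them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}] Put $d(T)=\dim T+{\rm trdeg}_{k_R}k_T$. By the dimension formula, $d(R)$ and $d(S)$ are not changed by transforms. The dimension inequality gives $d(S)\le d(R)$, so (\ref{dim}) holds when $\dim S=\dim R$.

If $R_1\rightarrow S_1$ is a local monomialization, then $\dim S_1\ge\dim R_1$, so $d(S)=d(R)$. Conversely, suppose that $d(S)=d(R)$. A regular transform of $S$ along $\nu$ is then essentially of finite type over $R$ by Lemma \ref{Spot}, and Theorem \ref{A} applies to it.
\end{proof}

\section{Factorization of birational extensions}

Suppose that $\Lambda$ is a totally ordered free abelian group of finite rank. A {\it move} on a basis of positive elements consists of choosing a subset of the basis and subtracting its least member from its other members. Karu \cite{K} proves that two nonsingular cones containing a vector with rationally independent coordinates have a common refinement by smooth star subdivisions along that vector. In terms of dual bases, this is the case $\Lambda\subset\RR$ of the following lemma.

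\begin{Lemma}\label{Karu} Any two positive bases of $\Lambda$ can be brought to the same basis by moves.
\end{Lemma}

\begin{proof} We use induction on the rank. By Karu's theorem we may assume that there is a convex subgroup $H$ with $0\ne H\ne\Lambda$. By the algorithm of Lemma \ref{Perron}, we may assume that a set of positive generators of $H$ consists of nonnegative combinations of each of the two bases. By convexity, each basis then consists of a basis of $H$ and a lift of a positive basis of $\Lambda/H$.

Moves in $H$ and in $\Lambda/H$ lift to moves in $\Lambda$. So we may assume that the parts in $H$ agree, and that the other members satisfy $b_i-b_i'\in H$. Write $b_i-b_i'=h_i-h_i'$, where $h_i$ and $h_i'$ are nonnegative combinations of the basis of $H$. Moves take $b_i$ and $b_i'$ to $b_i-h_i=b_i'-h_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}] By Lemma \ref{Spot} and Theorem \ref{Strong}, we may assume that $R\rightarrow S$ is strongly monomial, with the notation of Definition \ref{DefM}.

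Give $y,v$ rationally independent positive real weights, and let $\omega$ be the corresponding monomial valuation of $S$. Its value group is generated by the weights and its residue field is $k_S$. Distinct monomials in $x,u$ have distinct $\omega$-values, so $\omega$ is also a monomial valuation of $R$. Since $K=L$, its value group is generated by the values of $x,u$ and its residue field is $k_R$. Therefore $r=s$, $m=n$, $k_R=k_S$, and the matrix with rows $a_i$ is unimodular.

After multiplying the $y_j$ by units, $x$ and $y$ are thus bases of the same multiplicative group $\Lambda$, which is totally ordered by $\nu$. Let $S_0$ be the local ring of $R[y]$ at the center of $\nu$. Its maximal ideal is generated by the $\dim S$ elements $y,u$, and $\hat S_0\rightarrow\hat S$ is surjective. Hence this map is an isomorphism, and $S=\hat S_0\cap K=S_0$.

By Lemma \ref{Karu}, moves take both $x$ and $y$ to a common basis $z$. A move is the monoidal transform along $\nu$ whose center is generated by the chosen subset. The resulting transforms of $R$ and of $S$ are both equal to the local ring $T$ of $R[z]$ at the center of $\nu$.
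\end{proof}

\end{document}
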